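\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\F}{\mathbb{F}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbD}{\mathbb{D}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\sfe}{\mathsf{e}}
\newcommand{\E}{\mathop{\mathbf{E}}}
\newcommand{\dtv}{\mathrm{d_{TV}}}
\newcommand{\dH}{\mathrm{d_{H}}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\uns}{\mathrm{uns}}

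\begin{document}
\title{An Effective Characterization of Locally Testable Linear-Invariant Properties via Weak Characters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fix a prime $p$ and a finite set $\Sigma$.
We characterize the linear-invariant properties of functions $\F_p^n\to\Sigma$ that are testable with a constant number of queries, with explicit bounds in both directions.
Such a property is testable if and only if it reduces to the existence of an auxiliary function with prescribed statistics on subspaces of constant dimension.
The earlier characterization, due to Yoshida, covers affine-invariant properties, has a rank hypothesis, and gives no explicit bound.
Ours implies that an $\epsilon$-tester with $q$ queries yields an estimate of the distance to the property, to within $2\epsilon$, with $(2|\Sigma|/\epsilon)^{2^{2^{O(q)}}}$ queries.
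It also implies that the distance to the Reed--Muller code of any fixed degree, and to any fixed regularity-instance of any rank, can be estimated with $\mathrm{poly}(1/\epsilon)$ queries.
The proofs use neither the inverse theorem for the Gowers norms nor a regularity lemma for polynomials.
\end{abstract}

\section{Introduction}
A property tester reads a few values of a function and decides whether the function has a given property or is far from having it.
A basic goal is to identify the properties for which the number of values read need not grow with the domain, and to say how large this number is.

We consider functions $f:\F^n\to\Sigma$, where $\F=\F_p$ for a fixed prime $p$ and $\Sigma$ is finite.
The distance between two functions is the fraction of points where they differ.
For a property $\calP$, let $\calP_n$ be its set of members on $\F^n$.
We call $f$ \emph{$\epsilon$-close} to $\calP$ if $\dist(f,\calP_n)\le\epsilon$, and \emph{$\epsilon$-far} otherwise.

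\begin{definition}[Tester and estimator]
An \emph{$\epsilon$-tester} for $\calP$ is given $n$ and query access to $f$.
It accepts members of $\calP$, and rejects $\epsilon$-far functions, with probability at least $2/3$.
An \emph{$\epsilon$-estimator} outputs $\dist(f,\calP_n)\pm\epsilon$ with probability at least $2/3$.
The property is \emph{locally testable} (respectively \emph{estimable}) if for every $\epsilon>0$ there is such an algorithm whose number of queries is bounded independently of $n$.
\end{definition}

A property is \emph{linear-invariant} if it is preserved by invertible linear maps of the domain, and \emph{affine-invariant} if it is also preserved by translations.
Kaufman and Sudan~\cite{KS} initiated the general study of such properties.
Hatami and Lovett~\cite{HL} proved that locally testable affine-invariant properties are estimable.
Using this, Yoshida~\cite{Y14} proved that an affine-invariant property of Boolean functions is locally testable if and only if it reduces to finitely many \emph{regularity-instances} of sufficiently high rank.
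Such an instance asks that $f$ be close in Gowers norm to a prescribed function of a few non-classical polynomials.

Both results are qualitative.
Their regularization arguments have Ackermann-type losses, and they rest on the inverse theorem of Tao and Ziegler~\cite{TZ} for Gowers norms whose order grows with the number of queries.
As far as we know, no explicit bound is available for that theorem when $p$ is fixed and the order is large.

We give a characterization that holds for all linear-invariant properties, has no rank condition, and comes with explicit bounds.
For a function $f$ on a vector space $X$, let $\mu_{f,k}$ be the distribution of $f\circ L$, where $L:\F^k\to X$ is a uniformly random linear map.

\begin{definition}[Profile]
For a finite set $\Lambda$, the \emph{profile} of $f:X\to\Sigma$ is
\[
\calQ_{k,\Lambda}(f)=\{\mu_{(f,g),k}\mid g:X\to\Lambda\}.
\]
\end{definition}

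We think of $g$ as a certificate.
It takes the place of the polynomial sequence in a regularity-instance.
Distributions are compared in the statistical distance $\dtv$, and sets of distributions in the associated Hausdorff distance $\dH$.
Throughout, $E(k)$ stands for $2^{2^{Ck}}$, where $C$ depends only on $p$ and may change from one statement to the next.
Our main technical result is that profiles can be estimated.

\begin{theorem}\label{the:profile}
Let $k\ge1$ and $0<\epsilon\le1/2$.
There is a non-adaptive algorithm that makes $(2|\Sigma||\Lambda|/\epsilon)^{E(k)}$ queries to $f:\F^n\to\Sigma$ and, with probability at least $1-\epsilon$, outputs a finite set $\calQ'$ with $\dH(\calQ',\calQ_{k,\Lambda}(f))\le\epsilon$.
\end{theorem}

\begin{definition}[Local instance]
A \emph{local instance} $I=(\gamma,k,\Lambda,\calM)$ consists of a gap $\gamma\in(0,1]$, a dimension $k$, a finite set $\Lambda$, and a set $\calM$ of distributions on functions $\F^k\to\Sigma\times\Lambda$.
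A function $f$ \emph{satisfies} $I$ if $\calQ_{k,\Lambda}(f)$ meets $\calM$.
It \emph{nearly satisfies} $I$ if some member of $\calQ_{k,\Lambda}(f)$ is within $\gamma$ of a member of $\calM$.
\end{definition}

\begin{definition}[Locally reducible]
A local instance $I$ is a \emph{$\delta$-reduction} of $\calP_n$ if
\begin{itemize}
\item every $f\in\calP_n$ is $\delta$-close to a function satisfying $I$, and
\item every $f$ on $\F^n$ that nearly satisfies $I$ is $\delta$-close to $\calP$.
\end{itemize}
The property $\calP$ is \emph{locally reducible} if for every $\delta>0$ there is $s$ such that, for all $n\ge s$, $\calP_n$ has a $\delta$-reduction with $1/\gamma,k,|\Lambda|\le s$.
\end{definition}

The characterization consists of the next two theorems.
The first is a routine canonization, and the second is the substantial direction.

\begin{theorem}\label{the:forward}
Let $\calP$ be linear-invariant.
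Suppose that an algorithm with $q$ queries accepts members of $\calP_n$ with probability at least $a+4\gamma$ and $\delta$-far functions with probability at most $a$.
If $p^{q-n}\le\gamma$, then $\calP_n$ has a $\delta$-reduction with gap $\gamma$, dimension $q$, and $|\Lambda|=1$.
\end{theorem}

\begin{theorem}\label{the:backward}
Let $0<\delta\le1$.
If $\calP_n$ has a $\delta$-reduction $(\gamma,k,\Lambda,\calM)$, then it has a non-adaptive $2\delta$-estimator with $(2|\Sigma||\Lambda|/\gamma\delta)^{E(k)}$ queries.
\end{theorem}

\begin{corollary}\label{cor:main}
For a linear-invariant property, being locally testable, locally reducible, and estimable are equivalent.
An $\epsilon$-tester with $q$ queries yields a $2\epsilon$-estimator with $(2|\Sigma|/\epsilon)^{E(q)}$ queries.
\end{corollary}

For fixed $k$ the bound in Theorem~\ref{the:backward} is polynomial.
Hence reductions of bounded dimension with $|\Lambda|,1/\gamma\le\mathrm{poly}(1/\delta)$ are a sufficient condition for testability with $\mathrm{poly}(1/\epsilon)$ queries.
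Conditions of this kind were asked for in~\cite[Section~1.3]{Y14}.
Here is an example.

\begin{corollary}\label{cor:rm}
Fix $\Gamma:\F^C\to\Sigma$ and $d_1,\ldots,d_C<d$.
The property of being $\Gamma(P_1,\ldots,P_C)$ for polynomials $P_i:\F^n\to\F$ of degree at most $d_i$ has an $\epsilon$-estimator with $(p^C|\Sigma|/\epsilon)^{E(d)}$ queries.
In particular, the distance to the Reed--Muller code of any fixed degree can be estimated with $\mathrm{poly}(1/\epsilon)$ queries.
\end{corollary}

Our results also strengthen those of~\cite{Y14} in their original terms, which we recall in Section~\ref{sec:applications}.
Let $\exp_t$ be the $t$-fold iterate of $x\mapsto2^x$.

\begin{theorem}\label{the:regularity}
For every regularity-instance of complexity at most $s$, whatever its rank parameter, the property of satisfying it has an $\epsilon$-estimator with $(2/\epsilon)^{\exp_5(O(s))}$ queries.
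Consequently, the high-rank requirement can be deleted from the definition of regular-reducibility in~\cite{Y14}, and a regular-reducible property has an $\epsilon$-tester with $(2/\epsilon)^{\exp_5(O(s))}$ queries, where $s$ bounds the number and complexity of the instances for the parameter $\epsilon/4$.
\end{theorem}

\subsection{Related work}
The closest results are those of~\cite{HL,Y14}.
Yoshida~\cite{Y16} later gave a second qualitative characterization for the affine-invariant case, in terms of function limits, and applied it to degree-structural properties with rank conditions.
For one-sided error, Bhattacharyya et al.~\cite{BFHHL} treated locally characterized affine-invariant properties, and Tidor and Zhao~\cite{TiZ} characterized the testable linear-invariant properties.
All of these works use the inverse theorem.

Quantitative inverse theorems for $U^d$ are known when $p\ge d$~\cite{GM}, now with quasipolynomial bounds~\cite{M26}, and for some small orders in low characteristic~\cite{Tid,M24}.
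For quadratic polynomials over $\F_2$, a nearly closest codeword can be found with $n^2\log n\cdot(1/\epsilon)^{O(\log1/\epsilon)}$ queries~\cite{CBADG}.
We know of no earlier polynomial bound for estimating the distance to Reed--Muller codes of general degree.

For dense graphs, the characterization is due to Alon et al.~\cite{AFNS}, and estimability to Fischer and Newman~\cite{FN}.
Carenini and Seth~\cite{CS} recently showed that estimation costs only polynomially more than testing.
They describe a graph by short vertex labels and apply a subsampling theorem for dense constraint satisfaction.
That argument does not appear to cover subspaces, whose points are not sampled independently.
The equivalence of testability with the existence of locally checkable certificates was proved for graphs by Lov\'asz and Vesztergombi~\cite{LV}, and local reducibility is the analogue of their notion.

Several of our steps adapt known ideas.
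Weak characters are a finitary relative of the higher-order characters of Szegedy~\cite{Sz}; see also~\cite{CGS}.
Our construction of them starts from Gowers's additive quadruple argument~\cite{G01} and uses dependent random choice.
The use of the Hahn--Banach theorem follows~\cite{G10}.
Treating one degree at a time by means of a cocycle comes from ergodic theory~\cite{HK}.
Self-correction by plurality is from~\cite{BLR,AKKLR}.
Conditioning on a few variables to obtain independence is familiar from~\cite{AT,BRS}, and recording derivatives in a few directions from~\cite{BV}.
Our weak regularity step is that of~\cite{FK,TTV}.

\subsection{Proof sketch}
The difficulty in Theorem~\ref{the:profile} is the following.
Suppose that for each $m$-dimensional subspace someone supplies a certificate on that subspace.
We must produce one certificate on all of $\F^n$ with similar statistics.
By weak regularity, it suffices to do this for \emph{structured} functions, that is, functions nearly orthogonal to everything of small $U^d$ norm.
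We show by induction on $d$ that any assignment of structured functions to subspaces is, on smaller subspaces, close to the restriction of a random function on $\F^n$.

We first write a structured function as an average of \emph{weak characters} $\phi$.
Their defining feature is that any product of $p$ translates of $\phi$ is structured for $U^{d-1}$.
Finding them is much easier than finding polynomial phases, and costs only polynomial factors.

By induction, these products come from functions on $\F^n$.
They determine $\phi(x)$ up to a $p$-th root of unity $\sfe(\theta(x))$, and they determine the $d$-th derivatives of $\theta$.
So $\theta$ locally solves a linear system $\partial\theta=\rho$ that is defined on all of $\F^n$.
We show that this system has an approximate global solution.
After subtracting that solution, we are left with a classical polynomial on each subspace.
An entropy argument splits the polynomial into a part that is uniformly random and a part of lower degree, and both can be simulated on $\F^n$.

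This shows that a subspace of dimension $m=\mathrm{poly}(1/\epsilon)$ has nearly the same profile as $f$.
The same induction shows that the structured functions on $\F^m$ have a net of size $\exp(\mathrm{poly}(m/\epsilon))$.
Therefore $\mathrm{poly}(m/\epsilon)$ random points of the subspace determine its profile approximately.

\subsection{Discussion}
We bound query complexity only, and we treat only prime fields.
We do not prove a quantitative inverse theorem.
In particular, we do not bound the complexity of the \emph{regularity}-instances to which a testable property reduces; local instances avoid that question.
We do not know whether the exponent $E(q)$ in Corollary~\ref{cor:main} can be lowered substantially, or whether the loss is polynomial in $q$ as it is for graphs.

\subsection{Organization}
Section~\ref{sec:prelim} fixes notation.
Section~\ref{sec:weak} constructs weak characters, Section~\ref{sec:cube} solves the linear system, and Section~\ref{sec:poly} handles polynomials.
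These are combined in Section~\ref{sec:structured}.
We prove Theorem~\ref{the:profile} in Section~\ref{sec:profile}, the characterization in Section~\ref{sec:characterization}, and the applications in Section~\ref{sec:applications}.

\section{Preliminaries}\label{sec:prelim}
Implied constants depend only on $p$, accuracy parameters lie in $(0,1/2]$, and random variables take finitely many values.
We write $V=\F^n$ and $\sfe(a)=\exp(2\pi ia/p)$.
Complex conjugation is denoted by $\calC$.
A function is \emph{bounded} if its values lie in the closed unit disc $\bbD$.
Norms of functions are taken with respect to the uniform probability measure, and norms of vectors are unnormalized.
We often use that $s$ random vectors in $\F^N$ are linearly dependent with probability at most $p^{s-N}$.

\subsection{Cubes and uniformity norms}
A \emph{$d$-cube} in a vector space $W$ is a tuple $c=(x;h_1,\ldots,h_d)\in W^{d+1}$.
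Its vertices are $c_\omega=x+\omega\cdot h$ for $\omega\in\{0,1\}^d$.
It is \emph{nondegenerate} if $h_1,\ldots,h_d$ are linearly independent, and \emph{generic} if $x,h_1,\ldots,h_d$ are.
For $\theta$ with values in an abelian group, put $\partial\theta(c)=\sum_\omega(-1)^{|\omega|}\theta(c_\omega)$.
A function $W\to\F^r$ is a polynomial of degree less than $d$ exactly when $\partial$ annihilates it on all $d$-cubes.

Put $\Delta_hf(x)=f(x)\overline{f(x+h)}$, and let $\Delta_{(h_1,\ldots,h_\ell)}$ be the composition.
The Gowers norm is given by $\|f\|_{U^d}^{2^d}=\E_c\prod_\omega\calC^{|\omega|}f(c_\omega)$, and it increases with $d$.
We use two standard consequences of the Cauchy--Schwarz inequality (see~\cite{G01,TV}).
The first is
\begin{equation}\label{eq:gcs}
\Bigl|\E_c\prod_\omega\calC^{|\omega|}f_\omega(c_\omega)\Bigr|\le\prod_\omega\|f_\omega\|_{U^d}.
\end{equation}
The second says that, if each $b_i:W^d\to\bbD$ is independent of $y_i$, then for every $z$,
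\begin{equation}\label{eq:box}
\Bigl|\E_y g(z+y_1+\cdots+y_d)\prod_ib_i(y)\Bigr|\le\|g\|_{U^d}.
\end{equation}
For bounded $f_\omega$, the substitution $x=z-\sum y_i$ turns~\eqref{eq:box} into
\begin{equation}\label{eq:vn}
\Bigl|\E_{x,y}g(x)\prod_{\omega\ne0}f_\omega(x+\omega\cdot y)\prod_ib_i(y)\Bigr|\le\|g\|_{U^d}.
\end{equation}

Now let $v_1,v_2,\ldots\in\F^k$ be nonzero and pairwise non-proportional, and let $f_2,f_3,\ldots$ be bounded.
For a random linear map $L:\F^k\to W$ we have
\begin{equation}\label{eq:count}
\Bigl|\E_L\prod_if_i(Lv_i)\Bigr|\le\|f_1\|_{U^{pk}}.
\end{equation}
Indeed, we may assume that $v_1$ is the first basis vector.
The at most $pk$ forms $x_1$ and $x_1-ax_i$ ($i\ge2$, $a\in\F$) equal $1$ at $v_1$, and every other $v_i$ is killed by one of them.
Call them $\ell_j$, replace $L$ by $L+\sum_j\ell_j(\cdot)y_j$, and apply~\eqref{eq:box}.

\begin{definition}[Structured function]
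A bounded function $\Phi$ on $W$ is \emph{$(d,K,\epsilon)$-structured} if $|\E\Phi g|\le K\|g\|_{U^d}+\epsilon$ for every bounded $g$.
We always assume $K\ge1$.
\end{definition}

The \emph{dual function} of $g:W\to[-1,1]$ is $x\mapsto\E_{h\in W^d}\prod_{\omega\ne0}g(x+\omega\cdot h)$.
It is $(d,1,0)$-structured by~\eqref{eq:gcs}, and its correlation with $g$ is $\|g\|_{U^d}^{2^d}$.

\subsection{Tables}
The next definition formalizes an assignment of functions to subspaces.

\begin{definition}[Table]
An \emph{$m$-dimensional table} is a pair $(A,Y)$ of jointly distributed random variables, where $A:\F^m\to V$ is a uniformly random linear map and $Y$ is a function from $\F^m$ to a metric space.
Its \emph{$k$-restriction} is the table $(A',Y')=(AB,Y\circ B)$, where $B:\F^k\to\F^m$ is an independent uniformly random linear injection.

The table is \emph{$(k,\epsilon)$-global} if its $k$-restriction can be coupled with a random function $G$ on $V$, called a \emph{seed}, so that $G$ is independent of $A'$ and
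\[
\E\dist\bigl(Y'(v),G(A'v)\bigr)\le\epsilon
\]
for an independent uniformly random $v\in\F^k\setminus\{0\}$.
\end{definition}

We use the discrete metric on finite sets and the $\ell^1$ metric on $\bbC^T$.
Three facts follow directly from the definition.
\begin{itemize}
\item If $\sigma$ is independent of $A$, and the table is $(k,\epsilon_\sigma)$-global conditionally on $\sigma$, then it is $(k,\E\epsilon_\sigma)$-global.
\item A table is $(k,\epsilon)$-global if its $l$-restriction is, for some $l\ge k$.
\item Two tables whose laws are at statistical distance $\tau$ can be coupled so that they have the same $A$ and are equal with probability $1-\tau$.
\end{itemize}
A coupling with a seed extends to any other random variables of the original table, by sampling them conditionally on $(A',Y')$.
The first two facts then let us work in stages: find a seed for some of the data, pass to the restriction, condition on the seed, and treat the result as a new table.

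\section{Structured Functions are Averages of Weak Characters}\label{sec:weak}

\begin{definition}[Weak character]
Let $d\ge2$.
A bounded function $\phi$ on $W$ is a \emph{$(d,b,K',\eta)$-weak character} if $\|\phi\|_{U^d}\ge b^2$ and, for all $u_1,\ldots,u_p\in W$, the function $\prod_{a=1}^p\phi(x+u_a)$ is $(d-1,K',\eta)$-structured.
\end{definition}

It is important in the next lemma that $b$ does not depend on $\eta$.

\begin{lemma}\label{lem:inverse}
For $d\ge2$ and $\delta>0$ there is $b\ge\delta^{2^{O(d)}}$, and for each $\eta>0$ there is $K'\le(\delta\eta)^{-2^{O(d)}}$, with the following property.
If $F$ is bounded and $\|F\|_{U^d}\ge\delta$, then $|\E F\phi|\ge b$ for some $(d,b,K',\eta)$-weak character $\phi$.
\end{lemma}
\begin{proof}
Put $\ell=d-2$ and $\delta_1=\delta^{2^d}/2$.
By Parseval's identity, $\|F\|_{U^d}^{2^d}\le\E_{h\in W^\ell}\max_\xi|\widehat{\Delta_hF}(\xi)|^2$.
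So there are a set $H\subseteq W^\ell$ of density at least $\delta_1$ and frequencies $\xi(h)$ with $|\widehat{\Delta_hF}(\xi(h))|^2\ge\delta_1$ for $h\in H$.

\emph{Step 1: a graph on $H$.}
Let $\mathrm{Sp}(h)$ be the set of $\zeta$ with $|\widehat{\Delta_hF}(\zeta)|\ge\delta_1/2$.
It has at most $M=4/\delta_1^2$ elements.
Write $h_{-i}$ for $h$ with its $i$-th entry removed, and $(a,h_{-i})$ for $h$ with that entry replaced by $a$.
Call $h,h'\in H$ \emph{$i$-adjacent} if $h_{-i}=h'_{-i}$ and $\xi(h)-\xi(h')\in\mathrm{Sp}(h_i-h_i',h_{-i})$.

Fix $h_{-i}$, put $g=\Delta_{h_{-i}}F$, and let $H'$ be any subset of $H$ on this line, identified with a subset of $W$.
For suitable unimodular $\beta_a$,
\[
\delta_1^{1/2}|H'|\le\E_xg(x)\sum_{a\in H'}\beta_a\overline{g(x+a)}\sfe(-\xi(a)\cdot x).
\]
The Cauchy--Schwarz inequality in $x$ gives
$\delta_1|H'|^2\le\sum_{a,a'\in H'}|\widehat{\Delta_{a-a'}g}(\xi(a)-\xi(a'))|$.
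Hence $H'$ contains at least $\delta_1|H'|^2/2$ ordered $i$-adjacent pairs.

\emph{Step 2: a well-connected subset.}
Put $\gamma=\delta_1^2/4d$ and $H_\ell=H$.
Let $H_{i-1}$ consist of those elements of $H_i$ that are $i$-adjacent to at least $\gamma|W|$ elements of $H_i$.
By Step 1, $H_i\setminus H_{i-1}$ has density at most $2\gamma/\delta_1$ on each line in direction $i$.
So $H_0$ has density at least $\delta_1/2$.
For $h\in H_0$, let $N(h)$ be the set of $y\in W^\ell$ such that, for each $i$, the points $(y_1,\ldots,y_{i-1},h_i,\ldots,h_\ell)$ and $(y_1,\ldots,y_i,h_{i+1},\ldots,h_\ell)$ are $i$-adjacent.
This set has density at least $\gamma^\ell$.

Put $\beta=\delta_1\gamma^\ell/2$ and $\kappa=\eta\beta/2p$.
Call a pair $(h,h')$ \emph{bad} if $N(h)\cap N(h')$ has density less than $\kappa$.
For random $y$, let $S=\{h\in H_0\mid y\in N(h)\}$.
The expected density of $S$ is at least $\beta$, and the expected density in $W^{2\ell}$ of the bad pairs of $S^2$ is at most $\kappa$.
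Consider the first density minus $\beta/2\kappa$ times the second.
Its expectation is at least $\beta/2$, so we can fix $y$ for which $S$ has density at least $\beta/2$ and its bad pairs have density at most $2\kappa/\beta=\eta/p$.

\emph{Step 3: the function $\phi$.}
Define
\[
\phi(x)=\E_{h\in W^\ell,\,t\in W}1_S(h)\,\sfe(\xi(h)\cdot t)\prod_{\omega\in\{0,1\}^{d-1}\setminus\{0\}}\calC^{|\omega|}F(x+\omega\cdot(h,t)).
\]
Then $\E F\phi=\E_h1_S(h)|\widehat{\Delta_hF}(\xi(h))|^2\ge b:=\beta\delta_1/2$.
The Cauchy--Schwarz inequality in $(h,t)$, followed by~\eqref{eq:gcs}, gives $|\E g\phi|\le\|g\|_{U^d}$ for every $g$.
Taking $g=\overline\phi$ yields $\|\phi\|_{U^d}\ge\|\phi\|_2^2\ge b^2$.

\emph{Step 4: products of translates.}
Let $g$ be bounded.
Expand $\E_xg(x)\prod_a\phi(x+u_a)$, writing the variables of the $a$-th factor as $(h+v_a,t+t_a)$ with $v_1=0$ and $t_1=0$.
For fixed $v_a,t_a$ we obtain an expression
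\begin{equation}\label{eq:product}
\E_{x,h,t}g(x)\prod_{\omega\ne0}f_\omega(x+\omega\cdot(h,t))\;w(h)\;\sfe\Bigl(t\cdot\sum_{a=2}^p\bigl(\xi(h+v_a)-\xi(h)\bigr)\Bigr).
\end{equation}
Here $f_\omega$ and $w$ are bounded, $w$ vanishes unless every $h+v_a$ lies in $S$, and we used $p\,\xi(h)=0$.
Discard the $h$ for which some pair $(h,h+v_a)$ is bad.
On average over the $v_a$ this costs at most $\eta$.

For the remaining $h$ and each $a\ge2$, insert an average over $z_a\in W^\ell$ of the indicator of $h+z_a\in N(h)\cap N(h+v_a)$, divided by the density of this intersection.
This weight has mean $1$ and is at most $1/\kappa$.
Fix the $z_a$.
Where the weight is nonzero, $\xi(h+v_a)-\xi(h)$ telescopes along the two paths from $h$ and $h+v_a$ to $h+z_a$.
In each path, the step in direction $i$ contributes an element of a set $\mathrm{Sp}(\cdot)$ whose argument does not depend on $h_i$, because the length of the step depends only on $z_a$ and $v_a$.

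Order each set $\mathrm{Sp}(\cdot)$, and partition the values of $h$ according to the positions of these $2\ell(p-1)$ elements in their sets.
There are at most $M^{2\ell(p-1)}$ parts.
On each part the last factor of~\eqref{eq:product} equals $\prod_i\sfe(t\cdot\zeta_i(h_{-i}))$ for some functions $\zeta_i$.
All other weights, including the indicator of the part, are independent of $t$.
So~\eqref{eq:vn} applies with $y=(h,t)\in W^{d-1}$.
This proves the lemma with $K'=(M^{2\ell}/\kappa)^{p-1}$.
\end{proof}

\begin{corollary}\label{cor:decomposition}
Let $d\ge2$, let $b,K'$ be as in Lemma~\ref{lem:inverse} with $\delta=\epsilon/K$, and put $r=\lceil(b\epsilon)^{-2}\rceil$.
For every $(d,K,\epsilon)$-structured $\Phi$ there are $(d,b,K',\eta)$-weak characters $\phi_1,\ldots,\phi_r$ with $\|\Phi-\frac1{br}\sum_i\phi_i\|_1\le3\epsilon$.
\end{corollary}
\begin{proof}
The weak characters form a nonempty compact set, invariant under unimodular scalars.
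Suppose that $\Phi$ is at $L^1$ distance more than $2\epsilon$ from $b^{-1}$ times their convex hull.
By the separation theorem there is $F$ with $\|F\|_\infty=1$ and $|\E F\Phi|>b^{-1}\max_\phi|\E F\phi|+2\epsilon$.
Since $\Phi$ is structured, $\|F\|_{U^d}\ge\epsilon/K$.
Lemma~\ref{lem:inverse} now gives $|\E F\Phi|>1$, which is impossible.
Finally, sampling $r$ terms from a convex combination of bounded functions gives expected $L^2$ error at most $r^{-1/2}\le b\epsilon$.
\end{proof}

\section{Locally Solvable Cube Equations are Nearly Solvable}\label{sec:cube}
Fix $d\ge1$ and a finite abelian group.
Let $\rho$ be a function from the $d$-cubes of a vector space $X$ to this group, and put
\[
\err(\rho)=\min_s\Pr_c[\partial s(c)\ne\rho(c)],
\]
where $s$ ranges over the functions on $X$ and $c$ is uniform.
For an affine map $L:\F^N\to X$, let $\rho L$ be the function $c\mapsto\rho(Lc)$.
Call $L$ \emph{solvable} if some $\theta$ on $\F^N$ has $\partial\theta=\rho L$ on all nondegenerate cubes.
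Put $m_0=\kappa d^4$, where $\kappa$ is a large absolute constant.
Let $\uns(\rho)$ be the probability that a uniformly random affine map $\F^{m_0}\to X$ is not solvable.
For maps from spaces of smaller dimension, this probability can only be smaller.

\begin{lemma}\label{lem:cube}
If $\dim X\ge m_0$, then $\err(\rho)\le2^{O(d^3)}\uns(\rho)$.
\end{lemma}

The proof alternates between correcting a solution and enlarging its domain.
Put $C_1=2^{2d+3}$.

\begin{claim}\label{cla:correct}
If $\err(\rho)\le1/C_1$, then $\err(\rho)\le C_1\uns(\rho)$.
Moreover, every function $s$ is at distance at most $C_1\Pr_c[\partial s(c)\ne0]$ from a function that $\partial$ annihilates on all $d$-cubes.
\end{claim}
\begin{proof}
Let $\lambda=\partial s-\rho$, and suppose that $\epsilon:=\Pr[\lambda\ne0]\le1/C_1$.
Let $\lambda^*(x)$ be the most frequent value of $\lambda(x;h)$.
Let $u_x$ be the probability that a random affine map from $\F^{m_0}$ is unsolvable, given that it sends $0$ to $x$.
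Define $u_c$ in the same way, given that it sends the standard $d$-cube to $c$.
Both have mean $\uns(\rho)$.

If the map with base point $x$ and directions $h,h'\in X^d$ is solvable, then $\lambda$ pulls back to a function of the form $\partial(\cdot)$ on nondegenerate cubes.
Hence
\[
\sum_\omega(-1)^{|\omega|}\lambda(x+\omega\cdot h;h')=\sum_\omega(-1)^{|\omega|}\lambda(x+\omega\cdot h';h).
\]
For fixed $x$, the cubes with $\omega\ne0$ are uniform.
So $\lambda(x;h)=\lambda(x;h')$, and therefore also $\lambda(x;h)=\lambda^*(x)$, holds with probability at least $1-u_x-2^{d+1}\epsilon$.

Now let $c=(x;y)$ have $u_c\le1/4$ and $u_{c_\omega}\le2^{-d-2}$ for all $\omega$.
Choose $h^0,\ldots,h^d\in X^d$ at random, and put $h^\omega=h^0+\sum_i\omega_ih^i$.
For $\nu\in\{0,1\}^d$, let $c^\nu$ be the cube with base point $x+\nu\cdot h^0$ and directions $y_i+\nu\cdot h^i$.
It is uniform when $\nu\ne0$.
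If the map with base point $x$ and these $d(d+2)$ directions $y,h^0,\ldots,h^d$ is solvable, then
\[
\sum_\omega(-1)^{|\omega|}\lambda(c_\omega;h^\omega)=\sum_\nu(-1)^{|\nu|}\lambda(c^\nu).
\]
With probability at least $1-\frac14-2^d(2^{-d-2}+2^{d+1}\epsilon)-2^d\epsilon>0$, the identity holds, its left side is $\partial\lambda^*(c)$, and its right side is $\lambda(c)$.
Thus $\partial(s-\lambda^*)(c)=\rho(c)$.
By Markov's inequality we excluded at most a $(4+2^{2d+2})\uns(\rho)$ fraction of the cubes, which proves the first statement.

If $\rho=0$, no cube is excluded.
Also, $\lambda^*(x)\ne0$ forces $\Pr_h[\lambda(x;h)\ne0]\ge1/2$, so $\Pr[\lambda^*\ne0]\le2\epsilon$.
The second statement follows, as it is trivial when $\epsilon>1/C_1$.
\end{proof}

For $N\ge m_0$, split $\F^N=X_1\oplus\cdots\oplus X_d$ into blocks of nearly equal dimension.
Call $\omega\in\{0,1\}^d$ \emph{proper} if it is not constant, and let $X_\omega=\bigoplus_{\omega_i=1}X_i$.
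For proper $\omega$, its dimension $N_\omega$ lies between $N/2d$ and $(1-1/2d)N$.
Put $\zeta=p^{-m_0/3d}$.

\begin{claim}\label{cla:double}
Let $L:\F^N\to X$ be a uniformly random affine map, with restrictions $L_\omega$ to $X_\omega$.
Then $\err(\rho L)\le\sum_{\omega\text{ proper}}\err(\rho L_\omega)+\beta(L)$, where $\beta\ge0$ and $\E\beta\le\uns(\rho)+\zeta$.
\end{claim}
\begin{proof}
Let $s_\omega$ attain $\err(\rho L_\omega)$ for proper $\omega$, and put $s_0=0$.
Write $x_i$ and $x_\omega$ for the projections of $x$ to $X_i$ and $X_\omega$.
Define $s$ by
\[
(-1)^ds(x)+\sum_{\omega\ne(1,\ldots,1)}(-1)^{|\omega|}s_\omega(x_\omega)=\rho L(0;x_1,\ldots,x_d).
\]
Let $c$ be a random cube in $\F^N$.
Let $M:\F^{d(d+1)}\to\F^N$ be the linear map sending the basis vectors to the projections of the $d+1$ entries of $c$ to the $d$ blocks.
Suppose that $LM$ is solved by $\theta$.
At each vertex $x$ of $c$, the right side above equals $\sum_\omega(-1)^{|\omega|}\theta(x_\omega)$, where $\theta$ is evaluated at the natural preimages under $M$.
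Take the alternating sum over the vertices.
The terms with $\omega=0$ cancel.
We find that $\partial s(c)-\rho L(c)$ is a signed sum of the values of $\partial s_\omega-\rho L_\omega$ at the projections of $c$ to the proper $X_\omega$.
These projections are uniform cubes.
So we may take $\beta(L)=\Pr_c[LM\text{ is unsolvable}]$.
The map $M$ is injective except with probability $dp^{d+1-N/2d}\le\zeta$, and for injective $M$ the map $LM$ is uniform.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cube}]
Let $N=\dim X$.
A random affine map $L:\F^N\to X$ is bijective with probability more than $1/4$, and then $\err(\rho L)=\err(\rho)$.

First suppose that $N\le10dm_0$.
Apply Claim~\ref{cla:double} recursively until all dimensions lie between $m_0/2d$ and $m_0$.
This takes $O(d\log2d)$ rounds.
In such a dimension the expected value of $\err$ is at most $\uns(\rho)+\zeta$, because at most a $\zeta$ fraction of the cubes are degenerate.
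Hence $\err(\rho)\le C_2(\uns(\rho)+\zeta)$, where $C_2=2^{O(d^3)}$ is at least $1$ and does not depend on $\kappa$.
Put $\tau=1/(100\cdot2^dC_1^2C_2)$, and take $\kappa$ large enough that $\zeta\le\tau$.

We prove by induction on $N\ge m_0$ that
\[
\uns(\rho)\le\tau_N:=(1+1/N)\tau\quad\text{implies}\quad\err(\rho)\le C_1\uns(\rho).
\]
This gives the lemma with the constant $1/\tau$.
By Claim~\ref{cla:correct}, it suffices to show $\err(\rho)\le1/C_1$.
We have just done so for $N\le10dm_0$, so let $N>10dm_0$.

For two independent random affine maps $M,M':\F^{m_0}\to X_\omega$, the $2m_0+2$ points defining them are affinely independent except with probability $p^{2m_0+1-N_\omega}\le p^{-N/4d}$.
In that case $L_\omega M$ and $L_\omega M'$ are independent and uniform.
Therefore $\E(\uns(\rho L_\omega)-\uns(\rho))^2\le p^{-N/4d}$.
Since $\tau_{N_\omega}-\tau_N\ge\tau/N^2$, the probability that $\uns(\rho L_\omega)>\tau_{N_\omega}$ for some proper $\omega$ is at most $2^dN^4\tau^{-2}p^{-N/4d}$.
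This is below $1/16$ when $\kappa$ is large.
So there is a bijective $L$ for which the induction hypothesis applies to every $\rho L_\omega$ and $\beta(L)\le48\tau$.
Claim~\ref{cla:double} gives $\err(\rho)\le2^{d+1}C_1\tau+48\tau\le1/C_1$.
\end{proof}

\section{Tables of Polynomials are Global}\label{sec:poly}

\begin{proposition}\label{pro:poly}
Let $d,r,k\ge1$ and $n\ge m\ge(2rk/\epsilon)^{E(d)}$.
Let $(A,\theta)$ be an $m$-dimensional table with values in $\F^r$, and let $\rho$ be a fixed function on the $d$-cubes of $V$.
Suppose that $\Pr[\partial\theta(c)\ne\rho(Ac)]\le\eta$ for an independent random generic cube $c$ in $\F^m$.
Then the table is $(k,\epsilon+C_d\eta)$-global, where $C_d=2^{O(d^5)}$.
\end{proposition}

We argue by induction on $d$, and first reduce to polynomials.
Let $M:\F^{m_0}\to\F^m$ be a random affine map whose base point and directions are linearly independent.
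Then $AM$ is uniform, and $M$ sends each nondegenerate cube to a uniformly random generic cube.
A union bound gives $\uns(\rho)\le p^{m_0(d+1)}\eta$.
By Lemma~\ref{lem:cube}, there is $s:V\to\F^r$ with $\Pr[\partial s\ne\rho]\le2^{O(d^5)}\eta$.
By Claim~\ref{cla:correct}, $\theta-s\circ A$ is at expected distance at most $2^{O(d^5)}(\eta+p^{-m})$ from a polynomial $R$ of degree at most $j:=d-1$.

Adding $s$ to a seed for $R$ gives a seed for $\theta$.
So, after halving $\epsilon$, it suffices to show that $(A,R)$ is $(k,\epsilon)$-global.
By passing to the $m$-restriction, we may assume that its law is invariant under $\mathrm{GL}_m(\F)$.

If $j=0$, then $R$ is a constant.
The restrictions of $A$ to $\lfloor m/k\rfloor$ disjoint blocks of $k$ coordinates are independent.
By invariance, the mutual information between $R$ and any one of them is at most $r\log p/\lfloor m/k\rfloor$.
By Pinsker's inequality, $R$ can be coupled with a constant that is independent of this restriction and equals $R$ with probability $1-\epsilon$.
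From now on let $j\ge1$.

\subsection{Fixing a few directions}
Let $e_1,\ldots,e_m$ be the standard basis and $U_t=\langle e_1,\ldots,e_t\rangle$.
Let $\Psi_t(w)$ be the vector of coefficients of the polynomial $u\mapsto R(u+w)-R(w)$ on $U_t$.
It has at most $r(t+1)^j$ entries, and each is a polynomial in $w$ of degree less than $j$.
For a subspace $X$ with a given basis and $X\cap U_t=0$, put
\[
\calK_t(X)=\bigl(A|_{U_t+X},\ \Psi_t|_X\bigr).
\]
Note that $\calK_{t+1}(X)$ determines $\calK_t(X+\langle e_{t+1}\rangle)$.

For $h=(h_1,\ldots,h_j)$, put $T(h)=(-1)^j\partial R(x;h)$.
This is independent of $x$ and multilinear in $h$.
In any basis containing $h_1,\ldots,h_j$, it is the coefficient of the product of the corresponding $j$ variables.
Let $\mu_h$ be the conditional law of $T(h)$ given $\calK_t(\langle h\rangle)$.
The small parameter $\tau$ will be chosen later.

\begin{claim}\label{cla:pin}
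There is $t=O((jp^j+jk)r/\tau^2)$ with the following property.
Let $Z$ be a subspace with $Z\cap U_t=0$ whose basis consists of $h_1,\ldots,h_j$ and at most $jk$ further vectors.
Condition on $A|_{U_t+Z}$ and on all coefficients of $R|_{U_t+Z}$ other than $T(h)$.
Then the conditional law of $T(h)$ is at expected statistical distance at most $\tau$ from $\mu_h$.
The same holds for any coarser conditioning that determines $\calK_t(\langle h\rangle)$.
\end{claim}
\begin{proof}
Put $X_i=\langle h_{-i}\rangle$, and define the conditional entropies
\[
a_t=\mathrm H\bigl(T(h)\mid\calK_t(\langle h\rangle)\bigr),\qquad
b_t=\mathrm H\bigl(T(h)\mid\calK_t(\langle h\rangle),R|_{X_1},\ldots,R|_{X_j}\bigr).
\]
By invariance they do not depend on $h$, as long as $h$ is linearly independent modulo $U_t$.
The conditioning in $b_t$ consists exactly of $A$ and all coefficients of $R$ on $U_t+\langle h\rangle$ except $T(h)$.

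By the chain rule, $a_t-b_t=\sum_i\mathrm I(T(h);R|_{X_i}\mid\mathcal D_i)$, where $\mathcal D_i$ consists of $\calK_t(\langle h\rangle)$ and $R|_{X_{i'}}$ for $i'<i$.
Let $\mathcal E_i$ consist of $R|_{X_i\cap X_{i'}}$ for $i'<i$, and put $f_i(t)=\mathrm H(R|_{X_i}\mid\calK_t(X_i),\mathcal E_i)$.
To bound the $i$-th term, take $h_i=e_{t+1}$.
Then $\mathcal D_i$ determines $(\calK_t(X_i),\mathcal E_i)$.
Also $(\calK_{t+1}(X_i),\mathcal E_i)$ determines $(\mathcal D_i,T(h))$, since $X_{i'}=(X_i\cap X_{i'})+\langle e_{t+1}\rangle$.
So the $i$-th term is at most $f_i(t)-f_i(t+1)$.

Since $f_i\le rp^j\log p$ and $b_t\le r\log p$, telescoping gives
\[
\sum_{t<t_0}(a_t-b_{t+jk})\le(jp^j+jk)\,r\log p.
\]
Hence $a_t-b_{t+jk}\le\tau^2$ for some $t$ in the stated range.
Pinsker's inequality and invariance give the first assertion, and convexity gives the second.
\end{proof}

Fix this $t$.
Put $U=U_{t+j}$, $\Psi=\Psi_{t+j}$ and $W'=\langle e_{t+j+1},\ldots,e_m\rangle$.
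Write $\mathsf u_H$ for the uniform distribution on a subspace $H$, and put $\tau_1=(36j+pr+18)\sqrt\tau$.

\begin{claim}\label{cla:subgroup}
There is a subspace $H\le\F^r$, determined by $A|_U$ and $\Psi(0)$, such that for all linearly independent $h_1,\ldots,h_j\in W'$,
\[
\E\dtv(\mu_h*\mathsf u_H,\mu_h)\le\tau_1\qquad\text{and}\qquad\E\max_{y\in\F^r}\mu_h(y+H)\ge1-\tau_1.
\]
\end{claim}
\begin{proof}
Let $\nu_h$ be the law of the difference of two independent samples from $\mu_h$.
Suppose that $h,h'$ differ only in entry $i$, and that their $j+1$ vectors are independent modulo $U_t$.
Put $h''=(h_i+h_i',h_{-i})$, so that $T(h'')=T(h)+T(h')$.
Apply Claim~\ref{cla:pin} to $h$ and to $h''$, conditioning on $\calK_t(\langle h,h_i'\rangle)$ and $T(h')$.
This gives $\E\dtv(\mu_h+T(h'),\mu_{h''})\le2\tau$.
Applying it to $h'$, we may replace $T(h')$ by a sample from $\mu_{h'}$ at the cost of $\tau$.
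Comparing two such samples, we get
\begin{equation}\label{eq:shift}
\E\,\E_{g\sim\nu_{h'}}\dtv(\mu_h+g,\mu_h)\le6\tau.
\end{equation}
So $\nu_h*\nu_{h'}$ is at expected distance at most $6\tau$ from $\nu_h$, and by symmetry from $\nu_{h'}$.
Thus $\E\dtv(\nu_h,\nu_{h'})\le12\tau$.

Let $\nu=\nu_{(e_{t+1},\ldots,e_{t+j})}$, which is determined by $A|_U$ and $\Psi(0)$.
Changing one entry at a time, we see that $\E\dtv(\nu_h,\nu)\le12j\tau$ for $h$ in $W'$.
Together with~\eqref{eq:shift}, the same chain gives
\[
\E\dtv(\mu_h*\nu,\mu_h)\le18j\tau,\qquad\E\,\E_{g\sim\nu}\dtv(\nu+g,\nu)\le18\tau.
\]
Let $H$ be the span of all $g$ with $\dtv(\nu+g,\nu)\le\sqrt\tau$.
By Markov's inequality, $\E\nu(H)\ge1-18\sqrt\tau$.
Every element of $H$ is a sum of at most $pr$ such $g$, so $\dtv(\nu*\mathsf u_H,\nu)\le pr\sqrt\tau$.
The first assertion follows by comparing $\mu_h$, $\mu_h*\nu$, $\mu_h*\nu*\mathsf u_H$ and $\mu_h*\mathsf u_H$.
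The second follows from $\max_y\mu_h(y+H)\ge\nu_h(H)$.
\end{proof}

\subsection{Proof of Proposition~\ref{pro:poly}}
By invariance it suffices to treat the table $(A|_{W'},R|_{W'})$.
Let $\Pi$ be a linear projection of $\F^r$ onto $H$, chosen as a function of $H$.
Let $R^\circ$ be the sum of the terms of degree exactly $j$ in $R|_{W'}$, and put $\overline R=R|_{W'}-\Pi R^\circ$.

\emph{The part of lower degree.}
For a $j$-cube in $W'$ we have $\partial\overline R(x;h)=(-1)^j(1-\Pi)T(h)$.
By Claim~\ref{cla:subgroup} and invariance, for linearly independent $h$ this equals one fixed function of $(A|_U,Ah,\Psi|_{\langle h\rangle})$, except with probability $\tau_1$.

Condition on $A|_U$, which is independent of $A|_{W'}$.
The function $w\mapsto(\Psi(w),\Psi(0),\Pi)$ on $W'$ is a polynomial of degree less than $j$, with values in $\F^{r'}$ for some $r'\le r^2+2r(t+j+1)^j$.
By the induction hypothesis with $\rho=0$, its table is $(l,\epsilon_1)$-global, for parameters $l$ and $\epsilon_1$ chosen below.
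Pass to the $l$-restriction and condition on the seed.
For a random generic $j$-cube $(x;h)$, the seed is correct at all nonzero points of $\langle h\rangle$ except with probability $p^j\epsilon_1$.
So $\overline R$ now satisfies the hypothesis of the proposition for $j$-cubes, with an error whose mean is at most $\tau_1+p^j\epsilon_1$.
Apply the induction hypothesis a second time, with accuracy $\epsilon/4$, and remove the conditioning.
We conclude that the table of $(\Pi,\overline R)$ is $(k,\epsilon_2)$-global, where
\[
\epsilon_2=\epsilon/4+\epsilon_1+C_j(\tau_1+p^j\epsilon_1).
\]
Call its seed $(G^\Pi,G^{\overline R})$.

\emph{The random part.}
For a space $X$ and $H\le\F^r$, let $\mathcal H(X,H)$ be the span of the functions $g\ell_1\cdots\ell_j$, where $g\in H$ and the $\ell_i$ are linear forms on $X$.
Take linearly independent vectors $z_{i,a}\in W'$ for $i\le j$ and $a\le k$.
Let $Z$ be their span, and put $Bv=\sum_{i,a}v_az_{i,a}$.
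By invariance, $(AB,\Pi,R\circ B)$ has the same law as for a random injection $B$ into $W'$.

Consider the coefficient $T(z_{1,a_1},\ldots,z_{j,a_j})$ of $R|_{U+Z}$.
By Claims~\ref{cla:pin} and~\ref{cla:subgroup}, adding a uniform element of $H$ to it changes the joint law of $(A|_{U+Z},R|_{U+Z})$ by at most $2\tau+\tau_1\le3\tau_1$.
This operation does not change $H$.
Performing it independently for all $k^j$ choices of $(a_1,\ldots,a_j)$ therefore changes the law by at most $3k^j\tau_1$.
Its effect on $R\circ B$ is to add $\sum g_{a_1,\ldots,a_j}v_{a_1}\cdots v_{a_j}$, which is a uniform element $P_0$ of $\mathcal H(\F^k,H)$.

Use primes for the $k$-restriction.
Since $R'-\overline R{}'\in\mathcal H(\F^k,H)$, the law of $(A',R')$ is within $3k^j\tau_1$ of that of $(A',\overline R{}'+P_0)$.
Let $P$ be an independent uniform element of $\mathcal H(V,\F^r)$.
Whenever $A'$ is injective, $\Pi P\circ A'$ has the same conditional law as $P_0$.
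Hence
\[
G(y)=G^{\overline R}(y)+G^\Pi(y)P(y)
\]
is a seed for $R$ with error at most $\epsilon_2+3k^j\tau_1+p^{k-n}$.

\emph{Parameters.}
Put $\chi=2rk/\epsilon$.
The error is at most $\epsilon$ for some choice of $1/\tau$ and $1/\epsilon_1$ that is at most $\chi^{2^{O(d)}}$.
Then $t$ and $r'$ obey a bound of the same form.
Let $E_d$ be the exponent needed for $d$-cubes.
The second use of the induction hypothesis requires $l=\chi^{O(E_{d-1})}$, and the first requires $\dim W'\ge(2r'l/\epsilon_1)^{E_{d-1}}$.
Thus $E_d\le2^{O(d)}E_{d-1}^2$, and so $\log E_d=O(2^d)$.
\qed

\section{Structured Functions are Few and Global}\label{sec:structured}

\begin{theorem}\label{the:structured}
Let $d\ge1$.
\begin{enumerate}
\item[(a)] There is a set of at most $\exp((2Km/\epsilon)^{E(d)})$ functions such that every $(d,K,\epsilon)$-structured function on $\F^m$ is within $5\epsilon$ in $L^1$ of one of them.
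\item[(b)] Let $n\ge m\ge(2KTk/\epsilon)^{E(d)}$.
Let $(A,\Phi)$ be an $m$-dimensional table with values in $\bbC^T$ whose coordinates $\Phi_1,\ldots,\Phi_T$ are always $(d,K,\epsilon)$-structured.
Then the table is $(k,5T\epsilon)$-global.
\end{enumerate}
\end{theorem}

We first explain how a weak character is recovered from products of its translates.
Let $\|\phi\|_{U^d}^{2^d}\ge b_1>0$, and choose independent uniformly random $d$-cubes $w^1,\ldots,w^s$ in $\F^m$.
Put $N=1+s2^d$.
Let $Z(x)\in\bbD^N$ have the entries $\phi(x)$, indexed by $0$, and $\phi(x+w^i_\omega)$, indexed by $(i,\omega)$.
For vectors $y_\omega\in\bbD^N$, put
\[
Q\bigl((y_\omega)_\omega\bigr)=\frac1s\sum_{i=1}^s\prod_\omega\calC^{|\omega|}y_\omega[i,\omega].
\]
For any fixed cube $c$, the cubes $c+w^i$ are independent and uniform.
So $Q((Z(c_\omega))_\omega)$ is an empirical mean for $\|\phi\|_{U^d}^{2^d}$, and
\begin{equation}\label{eq:ray}
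\E\dist\bigl(Q((Z(c_\omega))_\omega),[b_1,\infty)\bigr)\le s^{-1/2}.
\end{equation}

We define three decoding maps, breaking ties by a fixed rule.
For $G\in\bbC^{N^p}$, let $z(G)\in\bbD^N$ minimize $\|z^{\otimes p}-G\|_1$.
For $Z\in\bbD^N$, let $\vartheta(Z,G)\in\F$ minimize $\|Z-\sfe(\vartheta)z(G)\|_\infty$.
Let $\varrho((G_\omega)_\omega)\in\F$ minimize the distance from $\sfe(\varrho)Q((z(G_\omega))_\omega)$ to $[b_1,\infty)$.

\begin{claim}\label{cla:decode}
Let $Z_\omega\in\bbD^N$ and $G_\omega$ be random, with $\E\|Z_\omega^{\otimes p}-G_\omega\|_1\le\alpha$ for each $\omega$ and $\E\dist(Q((Z_\omega)_\omega),[b_1,\infty))\le s^{-1/2}$.
Put $\theta_\omega=\vartheta(Z_\omega,G_\omega)$, $\alpha_1=8\alpha^{1/p^2}$ and $\eta_1=p(s^{-1/2}+2^d\alpha_1)/b_1$.
Then
\[
\E\|Z_\omega-\sfe(\theta_\omega)z(G_\omega)\|_\infty\le\alpha_1,\qquad
\Pr\Bigl[\sum_\omega(-1)^{|\omega|}\theta_\omega\ne\varrho((G_\omega)_\omega)\Bigr]\le\eta_1.
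\]
\end{claim}
\begin{proof}
Let $Z,z\in\bbD^N$ satisfy $\|Z^{\otimes p}-z^{\otimes p}\|_\infty\le a\le1$.
By symmetry, suppose that the largest modulus $\lambda$ among their entries is $|Z_i|$.
Since $Z_i^p-z_i^p=\prod_{\theta\in\F}(Z_i-\sfe(\theta)z_i)$, we can multiply $z$ by a $p$-th root of unity so that $|Z_i-z_i|\le a^{1/p}$.
Comparing $Z_i^{p-1}Z_l$ with $z_i^{p-1}z_l$ gives $\lambda^{p-1}|Z_l-z_l|\le2pa^{1/p}$ for every $l$.
As $|Z_l-z_l|\le2\lambda$, we get $|Z_l-z_l|\le4a^{1/p^2}$.
This bound is trivial for $a>1$.
Now $\|Z_\omega^{\otimes p}-z(G_\omega)^{\otimes p}\|_1\le2\|Z_\omega^{\otimes p}-G_\omega\|_1$, so the first assertion follows from Jensen's inequality.

Put $q=Q((z(G_\omega))_\omega)$.
By the first assertion, $\sfe(\sum_\omega(-1)^{|\omega|}\theta_\omega)\,q$ is at expected distance at most $s^{-1/2}+2^d\alpha_1$ from $[b_1,\infty)$.
So, except with probability $\eta_1$, this distance is less than $b_1/p$.
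A number this close to the ray has argument in $(-\pi/p,\pi/p)$, and at most one of the numbers $\sfe(a)q$, $a\in\F$, has such an argument.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:structured}]
We use induction on $d$.
Let $\Phi$ be $(1,K,\epsilon)$-structured, and choose a bounded $u$ with $\E(\Phi-\E\Phi)u=\|\Phi-\E\Phi\|_1$.
Testing against $(u-\E u)/2$ gives $\|\Phi-\E\Phi\|_1\le2\epsilon$.
Round $\E\Phi$ to an $\epsilon$-net of $\bbD$.
This proves (a) for $d=1$.
For (b), encode the rounded means as a constant in $\F^r$ with $r=O(T\log(1/\epsilon))$, and apply Proposition~\ref{pro:poly} with accuracy $\epsilon/2$.

Let $d\ge2$, and put $T=k=1$ in part (a).
Take $b$ and $r$ from Corollary~\ref{cor:decomposition}, and put $J=Tr$, $\epsilon'=b\epsilon$ and $b_1=b^{2^{d+1}}$.
We may assume $C_d\ge C_1$ of Claim~\ref{cla:correct}.
Choose $s$, and then $\eta$, so that with $\alpha=5JN^p\eta$ the quantities in Claim~\ref{cla:decode} satisfy
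\[
J\alpha_1+4C_dJ^2\eta_1\le\epsilon'/2.
\]
This is not circular, because $b$ and $r$ do not depend on $\eta$.
Finally take $K'$ from Corollary~\ref{cor:decomposition}.
All of $J,N^p,1/\eta,1/\epsilon',K'$ are at most $(2KT/\epsilon)^{2^{O(d)}}$.
For a $(d,b,K',\eta)$-weak character, every coordinate of $Z^{\otimes p}$ is $(d-1,K',\eta)$-structured.

(a) By Corollary~\ref{cor:decomposition}, it suffices to find an $\epsilon'$-net for the weak characters and take $r$-tuples from it.
Given $\phi$, fix $w^1,\ldots,w^s$ so that~\eqref{eq:ray} holds on average over $c$.
Approximate each coordinate of $Z^{\otimes p}$ by a member of the net for $d-1$, and call the resulting vector-valued function $G$.
Put $\theta(x)=\vartheta(Z(x),G(x))$.
By Claim~\ref{cla:decode},
\[
\|\phi-\sfe(\theta)z(G)[0]\|_1\le\alpha_1,\qquad\Pr_c[\partial\theta(c)\ne\varrho((G(c_\omega))_\omega)]\le\eta_1.
\]
For each $G$, fix one function $\theta_G$ satisfying the second inequality, if there is one.
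By Claim~\ref{cla:correct}, $\theta-\theta_G$ is at distance at most $2C_d\eta_1$ from a polynomial $P$ of degree less than $d$.
So the functions $\sfe(\theta_G+P)z(G)[0]$ form the required net.
Their number is at most $p^{(m+1)^d}$ times the $N^p$-th power of the size of the net for $d-1$.
Thus the exponent grows by a factor $2^{O(d)}$ at each level.

(b) Decompose each $\Phi_i$ by Corollary~\ref{cor:decomposition}.
It suffices to show that the table of the resulting $J$ weak characters is $(k,\epsilon')$-global.
Choose $w^1,\ldots,w^s$ independently of the table, and form $Z$ for each of the $J$ characters.
By induction, the table of all coordinates of the functions $Z^{\otimes p}$ is $(l,\alpha)$-global, where $l$ is chosen below.
Pass to the $l$-restriction $(A',Z')$ with its seed.

For each character, let $G$ be the corresponding part of the seed, and put $\theta(v)=\vartheta(Z'(v),G(A'v))$.
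Each vertex of a random generic cube $c$ in $\F^l$ is a uniform nonzero vector, and~\eqref{eq:ray} holds for $Z'$ at $c$.
So Claim~\ref{cla:decode} applies.
It shows that the vector of all $J$ functions $\theta$ satisfies $\partial\theta(c)=\rho(A'c)$ except with probability $J\eta_1$, where $\rho$ depends only on the seed.

Condition on the seed, and apply Proposition~\ref{pro:poly} to this $\F^J$-valued table with accuracy $\epsilon'/4J$.
We obtain a second seed $G'$, which predicts all the $\theta$ with average error probability at most $\epsilon'/4J+C_dJ\eta_1$.
Then the functions $y\mapsto\sfe(G'(y))z(G(y))[0]$, one for each character, form a seed with error at most
\[
J\alpha_1+2J(\epsilon'/4J+C_dJ\eta_1)\le\epsilon'.
\]
Proposition~\ref{pro:poly} requires $l=(2KTk/\epsilon)^{2^{O(2^d)}}$.
So the exponent in (b) grows by a factor $2^{O(2^d)}$ at level $d$, and it is $2^{O(2^d)}$ in total.
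\end{proof}

\section{Profiles are Estimable}\label{sec:profile}
Fix $k,\Sigma,\Lambda$, and put $d=pk$ and $N_0=(|\Sigma||\Lambda|)^{p^k}$.
A profile is the union, over $\lambda_0\in\Lambda$, of the parts coming from certificates with $g(0)=\lambda_0$.
The Hausdorff distance between two unions is at most the largest distance between corresponding parts.
We therefore fix $\lambda_0$, write $\calQ(f)$ for the corresponding part, and allow for a factor $|\Lambda|$ in the errors.

Since~\eqref{eq:count} needs non-proportional points, we group the points of each line through the origin.
Put $\widetilde\Sigma=\Sigma^{\F^*}$ and $\widetilde f(x)=(f(ax))_{a\in\F^*}$, and define $\widetilde\Lambda$ and $\widetilde g$ likewise.
A \emph{rule} $\nu$ on a space $X$ gives a distribution $\nu^\sigma(x)$ on $\widetilde\Lambda$ for each $x\in X$ and $\sigma\in\widetilde\Sigma$.
For $\pi=(\sigma,\lambda)\in\widetilde\Sigma\times\widetilde\Lambda$, put
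\[
\xi[f,\nu]_\pi(x)=1[\widetilde f(x)=\sigma]\,\nu^\sigma_\lambda(x).
\]
Define a distribution $\mu[f,\nu]$ on functions $\F^k\to\Sigma\times\Lambda$ as follows.
The origin gets the value $(f(0),\lambda_0)$.
Choose a random linear map $L:\F^k\to X$.
Independently for each line of $\F^k$, choose a random nonzero point $v$ on it, and draw the values at $(av)_{a\in\F^*}$ from $\xi[f,\nu](Lv)$.
A certificate $g$ is identified with the rule concentrated on $\widetilde g(x)$, and then $\mu[f,g]=\mu_{(f,g),k}$.

\begin{claim}\label{cla:rules}
Let $f,f':X\to\Sigma$ satisfy $f(0)=f'(0)$, and let $\nu,\nu'$ be rules.
\begin{enumerate}
\item[(i)] $\dtv(\mu[f,\nu],\mu[f',\nu'])\le N_0p^k\max_\pi\|\xi[f,\nu]_\pi-\xi[f',\nu']_\pi\|$, for both the $U^d$ norm and the $L^1$ norm.
\item[(ii)] For a random linear map $B:\F^l\to X$, $\E\dtv(\mu[f\circ B,\nu\circ B],\mu[f,\nu])\le N_0p^{k-l/2}$.
\item[(iii)] $\dist(\mu[f,\nu],\calQ(f))\le N_0p^{k-\dim X/2}$.
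\end{enumerate}
\end{claim}
\begin{proof}
For (i), fix an outcome and the chosen points, replace the factors one line at a time, and use~\eqref{eq:count} or the triangle inequality.

For (ii), two independent random linear maps $M,M':\F^k\to\F^l$ are jointly injective except with probability $p^{2k-l}$.
In that case $BM$ and $BM'$ are independent and uniform.
So the probability of each outcome has mean square error at most $p^{2k-l}$.

For (iii), define a random $g$ with $g(0)=\lambda_0$.
Independently for each line of $X$, choose a random nonzero point $x$ on it and draw $\widetilde g(x)$ from $\nu^{\widetilde f(x)}(x)$.
The restrictions of $g$ along two jointly injective maps are independent and have the right laws, so the same second moment bound applies.
\end{proof}

Put $\delta=\epsilon/(20|\Lambda|N_0p^k)$, $\alpha=\delta^{2^d}$ and $T=|\widetilde\Sigma||\widetilde\Lambda|\lceil\alpha^{-2}\rceil$.
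Note that $T\le(2|\Sigma||\Lambda|/\epsilon)^{2^{O(k)}}$.

\begin{claim}\label{cla:weak}
There is a map $\Gamma$ from $\bbR^T$ to $\widetilde\Sigma$-indexed families of distributions on $\widetilde\Lambda$, each of whose coordinates is $1$-Lipschitz for the $\ell^1$ norm, with the following property.
For all $f:X\to\Sigma$ and $g:X\to\Lambda$, there are dual functions $D=(D_1,\ldots,D_T)$ with $\|\xi[f,g]_\pi-\xi[f,\Gamma(D)]_\pi\|_{U^d}\le\delta$ for all $\pi$.
\end{claim}
\begin{proof}
Fix $\sigma$, and start with $\nu^\sigma$ uniform.
Suppose that the difference for $\pi=(\sigma,\lambda)$ has norm greater than $\delta$, and let $D'$ be its dual function.
Add $\alpha D'(x)$ to $\nu^\sigma_\lambda(x)$, and project back to the simplex in the Euclidean metric.
The potential $\E_x1[\widetilde f(x)=\sigma]\,\|1_{\widetilde g(x)}-\nu^\sigma(x)\|_2^2$ starts at most $1$, and it drops by at least $2\alpha^2-\alpha^2$.
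So there are at most $\alpha^{-2}$ steps.
Reserve one input of $\Gamma$ for each $\sigma$, step and $\lambda$, and put the zero function in the unused ones.
Projections are $1$-Lipschitz, so $\Gamma$ is as required.
\end{proof}

\begin{lemma}\label{lem:restrict}
Let $n\ge m\ge(2|\Sigma||\Lambda|/\epsilon)^{E(k)}$, and let $A:\F^m\to V$ be a random linear map.
Then $\E\dH(\calQ_{k,\Lambda}(f\circ A),\calQ_{k,\Lambda}(f))\le\epsilon$ for every $f:V\to\Sigma$.
\end{lemma}
\begin{proof}
Choose a $\delta$-dense subset of $\calQ(f)$ with at most $(2N_0/\delta)^{N_0}$ elements, and restrict the corresponding certificates along $A$.
By Claim~\ref{cla:rules}(ii), the expected sum of the resulting errors is at most $\delta$.
So the expected largest distance from a member of $\calQ(f)$ to $\calQ(f\circ A)$ is at most $2\delta$.

For the other direction, choose $Y=Y(A)$ so that $\mu[f\circ A,Y]$ is a member of $\calQ(f\circ A)$ farthest from $\calQ(f)$.
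Let $D=D(A)$ be given by Claim~\ref{cla:weak} for $f\circ A$ and $Y$.
Let $l$ be the least integer with $p^{-l/2}\le\delta$.
By Theorem~\ref{the:structured}(b), the table $(A,D)$ is $(l,\delta)$-global.
Let $(A',D')$ be its $l$-restriction and $G$ its seed, which we may take real.
Consider the sequence
\[
\mu[fA,Y],\quad\mu[fA,\Gamma(D)],\quad\mu[fA',\Gamma(D')],\quad\mu[fA',\Gamma(GA')],\quad\mu[f,\Gamma(G)],
\]
where juxtaposition denotes composition.
The expected distance between consecutive terms is at most $2N_0p^k\delta$, for the following reasons.
The first step uses Claim~\ref{cla:rules}(i) with the $U^d$ norm.
The second uses (ii), since a random injection and a random linear map $\F^l\to\F^m$ are at statistical distance at most $p^{l-m}$.
The third uses (i) with the $L^1$ norm and the Lipschitz property, with an allowance of $p^{-l}$ for the origin.
The fourth uses (ii), since $G$ is independent of $A'$.
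By (iii), the last term is within $N_0p^k\delta$ of $\calQ(f)$.
Summing these errors, and then summing over $\lambda_0$, proves the lemma.
\end{proof}

\begin{lemma}\label{lem:learn}
With $(2m|\Sigma||\Lambda|/\epsilon)^{E(k)}$ non-adaptive queries to $f:\F^m\to\Sigma$, one can find $f':\F^m\to\Sigma$ such that $\dH(\calQ_{k,\Lambda}(f),\calQ_{k,\Lambda}(f'))\le\epsilon$ with probability at least $1-\epsilon$.
\end{lemma}
\begin{proof}
If $p^{-m/2}>\delta$, read all of $f$.
Otherwise, let $\mathcal F$ be the class of functions $D_0\cdot\Gamma(D_1,\ldots,D_T)^\sigma_\lambda$, where the $D_i$ are dual functions.
By Theorem~\ref{the:structured}(a) and the Lipschitz property, $\mathcal F$ contains an $(\alpha/3)$-net $\mathcal F_0$ in $L^1$ with $\log|\mathcal F_0|\le(2m|\Sigma||\Lambda|/\epsilon)^{E(k)}$.

Query $f(0)$, and query $\widetilde f$ at $O(\alpha^{-2}\log(|\mathcal F_0||\widetilde\Sigma|/\epsilon))$ random points.
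By Hoeffding's inequality, with probability at least $1-\epsilon$ this determines all the averages $\E1[\widetilde f=\sigma]F$, for $F\in\mathcal F_0$, to within $\alpha/3$.
Output any $f'$ with $f'(0)=f(0)$ whose true averages are within $\alpha/3$ of these estimates.
The function $f$ itself qualifies.
Then
\[
\bigl|\E\bigl(1[\widetilde f=\sigma]-1[\widetilde{f'}=\sigma]\bigr)F\bigr|\le\alpha\qquad\text{for all }\sigma\text{ and all }F\in\mathcal F.
\]
Take for $D_0$ the dual function of $\xi[f,\Gamma(D)]_\pi-\xi[f',\Gamma(D)]_\pi$.
We see that this difference has $U^d$ norm at most $\delta$, for every $D$ and $\pi$.

Given a certificate $g$, let $D$ come from Claim~\ref{cla:weak}.
By Claim~\ref{cla:rules}(i) and (iii), $\mu[f,g]$ is close to $\mu[f,\Gamma(D)]$, this is close to $\mu[f',\Gamma(D)]$, and this is close to $\calQ(f')$.
Each error is at most $N_0p^k\delta$.
The same argument applies with $f$ and $f'$ exchanged, and for every $\lambda_0$.
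\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:profile}]
Let $m$ be the least dimension allowed by Lemma~\ref{lem:restrict} for the accuracy $\epsilon^2/4$.
If $n<m$, apply Lemma~\ref{lem:learn} to $f$.
Otherwise apply it to $f\circ A$ for a random $A:\F^m\to V$, with accuracy $\epsilon/2$.
Output the profile of $f'$.
Markov's inequality and the triangle inequality finish the proof.
\end{proof}

\section{Local Testability is Equivalent to Local Reducibility}\label{sec:characterization}

\begin{proof}[Proof of Theorem~\ref{the:forward}]
Run the algorithm on $f\circ M$ for a random $M\in\mathrm{GL}_n(\F)$.
By linear-invariance, its guarantees are unchanged.
This run can be simulated from $f\circ L$ for a random injection $L:\F^q\to V$: identify the $i$-th linearly independent query with the $i$-th basis vector of $\F^q$.
A random linear map is injective except with probability $p^{q-n}\le\gamma$.
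So the acceptance probability is $\mathrm{acc}(\mu_{f,q})\pm\gamma$, where $\mathrm{acc}(\mu)$ is the $\mu$-expectation of a fixed $[0,1]$-valued function.

Let $\calM=\{\mu\mid\mathrm{acc}(\mu)\ge a+3\gamma\}$.
Every member of $\calP_n$ satisfies this instance.
A function that nearly satisfies it is accepted with probability at least $a+\gamma$, and so it is $\delta$-close to $\calP$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:backward}]
We may assume that $\calP_n$ is nonempty.
Apply Theorem~\ref{the:profile} with certificate alphabet $\Sigma\times\Lambda$ and accuracy $\min(\gamma,\delta)/3$, obtaining a set $\calQ'$.
A certificate is now a pair $(h,g)$.
The distribution $\mu_{(f,h,g),k}$ determines $\dist(f,h)$, as the probability of disagreement at the first basis vector.
It also has $\mu_{(h,g),k}$ as a marginal.
Output the least disagreement probability $\widehat d$ among the members of $\calQ'$ whose marginal is within $\gamma/2$ of a member of $\calM$.

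Some $h$ satisfying the instance has $\dist(f,h)\le\dist(f,\calP_n)+\delta$.
Hence $\widehat d\le\dist(f,\calP_n)+2\delta$.
Conversely, the member of $\calQ'$ attaining $\widehat d$ is close to the distribution of an actual triple $(f,h,g)$.
This $h$ nearly satisfies the instance, and $\dist(f,h)\le\widehat d+\delta$.
Hence $\dist(f,\calP_n)\le\widehat d+2\delta$.
\end{proof}

Corollary~\ref{cor:main} follows by taking $a=1/3$ and $\gamma=1/12$ in Theorem~\ref{the:forward}, since an $(\epsilon/3)$-estimator gives an $\epsilon$-tester.
When $n$ is too small for the reduction to apply, we read the whole function.

\section{Polynomials and Regularity-Instances}\label{sec:applications}

\begin{proof}[Proof of Corollary~\ref{cor:rm}]
Take $k=d+1$ and $\Lambda=\F^C$.
Let $\calM$ consist of the distributions $\mu_{(\Gamma(P),P),k}$ for all admissible tuples $P$.
Suppose that $\mu_{(f,g),k}$ is within $\gamma$ of one of them.
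Then $f=\Gamma(g)$ outside a set of density $\gamma$, and $\partial g_i$ vanishes on all but a $\gamma$ fraction of the $(d_i+1)$-cubes.
By Claim~\ref{cla:correct}, $f$ is $(1+2^{2d+3}C)\gamma$-close to the property.
Choose $\gamma$ to make this $\epsilon/2$, and apply Theorem~\ref{the:backward}.
\end{proof}

We now recall the definitions of~\cite{Y14}.
From here on, a \emph{polynomial} of degree less than $s$ is a function $P:V\to\bbR/\bbZ$ with $P(0)=0$ that $\partial$ annihilates on all $s$-cubes.
Its \emph{depth} is the least $h\ge0$ with $p^{h+1}P=0$.
For $r\ge1$, a tuple $P=(P_1,\ldots,P_C)$ has \emph{rank less than $r$} if there are integers $\lambda_i$, with some $\lambda_iP_i\ne0$, such that $\sum\lambda_iP_i$ is a function of $r-1$ polynomials of degree less than $\max_i\deg(\lambda_iP_i)$.

A \emph{regularity-instance} specifies $\gamma>0$, integers $C,d,r$, degrees $d_i<d$, depths $h_i<d_i$, and a $[0,1]$-valued function $\Gamma$ on $\prod_i(p^{-h_i-1}\bbZ/\bbZ)$.
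Its complexity is $\max(1/\gamma,C,d,r)$.
A Boolean function $f$ \emph{satisfies} it if $\|f-\Gamma(P)\|_{U^d}\le\gamma$ for some $P$ with exactly these degrees and depths and with rank at least $r$.
A property is \emph{regular-reducible} if for every $\delta$ there is $s$ such that, for every $n$, some family of at most $s$ instances of complexity at most $s$ has two properties.
Every member of the property is $\delta$-close to satisfying one of them, and every $\epsilon$-far function is $(\epsilon-\delta)$-far from satisfying each of them.
In~\cite{Y14} the rank parameters must also exceed a threshold depending on $\delta$ and the other parameters.
We do not assume this.

Let $s$ be an integer bounding the complexity, and put $\mathbb A=p^{-s}\bbZ/\bbZ$.
We use the following consequence of~\cite[Lemma~1.7]{TZ}.
A polynomial of degree less than $s$ equals $p^{-s}\widetilde P(|x_1|,\ldots,|x_n|)$ modulo $1$.
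Here $|x_i|\in\{0,\ldots,p-1\}$ represents $x_i$, and $\widetilde P$ has nonnegative integer coefficients and degree less than $s$.

\begin{claim}\label{cla:rigid}
There is $\tau_0=1/\exp_2(O(s))$ with the following property.
Let $P$ be a tuple of at most $2s$ polynomials of degree less than $s$.
Let $g$ be a tuple of $\mathbb A$-valued functions with $\dtv(\mu_{g,s+1},\mu_{P,s+1})\le\tau\le\tau_0$.
Then $g$ is $2^{O(s)}\tau$-close to a tuple $P'$ of polynomials with the same image as $P$, such that $\deg(aP_i')=\deg(aP_i)$ for all $i$ and all integers $a$.
If $g_i$ is already a polynomial of degree less than $s$, then $P_i'=g_i$.
\end{claim}
\begin{proof}
By Lucas's theorem, the $i$-th base-$p$ digit of $\widetilde P$ is $\binom{\widetilde P}{p^i}$ modulo $p$.
Expanding this in products of binomials $\binom{|x_l|}{a_l}$ shows that, for $i<s$, it is an $\F$-valued polynomial of degree at most $sp^s$.
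So any event determined by the values of at most $2s$ polynomials of degree less than $s$ has an indicator of degree $2^{O(s)}$.
A nonzero $\F$-valued polynomial of degree $D$ is nonzero on at least a $2^{-D}$ fraction of the points.
Hence such an event has probability $0$ or at least $\tau_1=1/\exp_2(O(s))$.

By Claim~\ref{cla:correct}, $g$ is $2^{O(s)}\tau$-close to a tuple $P'$ that $\partial$ annihilates on all $s$-cubes.
We have $g(0)=0$, and $\partial g$ vanishes on all but a $\tau$ fraction of the $s$-cubes based at $0$.
The other vertices of such a cube are uniform, so $P'(0)=0$.
Therefore $\dtv(\mu_{P',s+1},\mu_{P,s+1})\le2^{O(s)}\tau$.
Choose $\tau_0$ so that this bound, and the distance from $g$ to $P'$, are less than $\tau_1$.
Then each of the events $P(x)=y$, and $a\,\partial P_i(c)\ne0$ for a random cube $c$ of dimension at most $s$, has positive probability exactly when the corresponding event for $P'$ does.
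The last assertion follows by considering the event $g_i\ne P_i'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:regularity}]
Let $k\ge s+1$ be a dimension $m$ allowed by Lemma~\ref{lem:restrict} for $(s+1)$-dimensional statistics, alphabets of size $|\mathbb A|^s$, and accuracy $\tau_0/10$.
We may take $k=\exp_3(O(s))$.
Let $\Lambda$ be the domain of $\Gamma$.
Let $\calM$ consist of all $\mu_{(f,P),k}$ such that $P$ witnesses that $f$ satisfies the regularity-instance.
Put $\delta=\epsilon/2$ and $\gamma'=\delta/\exp_4(C's)$ for a large constant $C'$.
If $p^{-n}>(\gamma')^3$, read the whole input.
Otherwise $n\ge k$, and we show that $(\gamma',k,\Lambda,\calM)$ is a $\delta$-reduction.
Theorem~\ref{the:backward} then gives the stated bound.

The first condition in the definition of a reduction is clear.
For the second, let $\mu_{(f',g),k}$ be within $\gamma'$ of $\mu_{(f,P),k}\in\calM$.
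By Claim~\ref{cla:rigid}, $g$ is $2^{O(s)}\gamma'$-close to a tuple $P'$ with the same image, degrees and depths as $P$.
In particular, $\dtv(\mu_{P,k},\mu_{P',k})<1/2$.

Suppose that $P'$ has rank less than $r$, as witnessed by a tuple $Q'$ of $r-1$ polynomials.
By Lemma~\ref{lem:restrict}, with probability at least $4/5$ a random $k$-dimensional restriction of $P$ has an $(s+1)$-dimensional profile within $\tau_0/2$ of that of $P$.
The same holds for $P'$.
So some function on $\F^k$ has a profile within $\tau_0/2$ of both.
Hence there is $Q:V\to\mathbb A^{r-1}$ with $\dtv(\mu_{(P,Q),s+1},\mu_{(P',Q'),s+1})\le\tau_0$.
By Claim~\ref{cla:rigid}, we can replace $Q$ by polynomials so that $(P,Q)$ has the same image and degrees as $(P',Q')$.
Then $P$ has rank less than $r$, a contradiction.
So $P'$ has rank at least $r$.

It remains to adjust the Gowers norm, which we do by the random perturbation of~\cite[Section~3]{Y14}.
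We have $\|f'-\Gamma(P')\|_{U^d}^{2^d}\le\gamma^{2^d}+2^{O(s)}\gamma'$.
Independently at each $x$, with probability $\delta/2$, replace $f'(x)$ by a random bit of mean $\Gamma(P'(x))$.
Call the result $f''$.
The vertices of a nondegenerate cube are distinct, so
\[
\E\|f''-\Gamma(P')\|_{U^d}^{2^d}\le(1-\delta/2)\bigl(\gamma^{2^d}+2^{O(s)}\gamma'\bigr)+2p^{d-n}\le(1-\delta/4)\gamma^{2^d}.
\]
By Markov's inequality, $f''$ satisfies the regularity-instance with probability at least $\delta/4$.
By Chebyshev's inequality, $\dist(f',f'')>\delta$ with probability at most $4p^{-n}/\delta^2<\delta/4$.
So $f'$ is $\delta$-close to satisfying the instance, as required.

Finally, to test a regular-reducible property, take the family for the parameter $\epsilon/4$.
Estimate the distance to each of its instances to within $\epsilon/5$, using the median of $O(\log2s)$ runs.
Accept if and only if some estimate is at most $\epsilon/2$.
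\end{proof}

\end{document}
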